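\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\ssubset}{\subset\subset}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Regularity of proper mappings without pseudoconvexity]{Regularity of continuous proper holomorphic mappings without pseudoconvexity conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{32H40, 32H35, 32V10}
\begin{abstract}
Let $\Omega,\Omega'\ssubset\C^n$ be arbitrary smoothly bounded domains. We show that a proper holomorphic map from $\Omega$ to $\Omega'$ which is continuous on $\ov\Omega$ is smooth on $\ov\Omega$. In particular, a CR homeomorphism between compact, connected, smooth hypersurfaces in $\C^n$, $n\geq2$, is a diffeomorphism. The underlying local result is that the boundary singularities of a continuous map with discrete fibers form a local maximum set.
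\end{abstract}
\keywords{Proper holomorphic mapping, boundary regularity, local maximum set}
\maketitle

\section{Introduction}

A holomorphic map $F:\Omega\to\Omega'$ between bounded domains in $\C^n$ is proper if $F(z)$ tends to $b\Omega'$ whenever $z$ tends to $b\Omega$. Such a map is a branched covering of some finite degree. The boundary regularity problem asks whether $F$ is smooth on $\ov\Omega$ when both boundaries are smooth; throughout, smooth means $C^\infty$. This problem is a main reason for studying the regularity of the Bergman projection. See \cite{DP98,PSS17} for its history.

We show that, on all smoothly bounded domains, the problem is equivalent to that of continuous extension.

\begin{theorem}\label{T:Main}
Let $\Omega,\Omega'\ssubset\C^n$ be smoothly bounded domains and $F:\Omega\to\Omega'$ a proper holomorphic map of degree $m$. If $F$ extends continuously to $\ov\Omega$, then the extension is smooth on $\ov\Omega$ and at most $m$-to-one.
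\end{theorem}

Nothing is assumed about the Levi forms, the type of the boundaries, the Bergman projections, or the modulus of continuity. We do not decide here whether continuity holds automatically.

\begin{corollary}\label{C:CR}
\begin{itemize}
\item[(i)] If a biholomorphism between smoothly bounded domains in $\C^n$, or its inverse, is uniformly continuous, then it extends to a diffeomorphism of the closures.
\item[(ii)] Every CR homeomorphism between compact, connected, smooth real hypersurfaces in $\C^n$, $n\geq2$, is a smooth diffeomorphism.
\end{itemize}
\end{corollary}

These statements fail locally. The map $(z_1,z_2)\mapsto(z_1+\sqrt{z_2},z_2)$ is an automorphism of $\{\im z_2>0\}$ and a homeomorphism of its closure, but it is singular along the complex line $\{z_2=0\}$. Our second result says that every singular set shares the maximum principle with this line.

Let $V$ be relatively open in $\ov\Omega$. We call a continuous map $F:V\to\ov{\Omega'}$ a \emph{boundary map} if it is holomorphic on $V\cap\Omega$ and $F^{-1}(b\Omega')=V\cap b\Omega$. Its \emph{singular set} $S$ consists of the points of $V$ which have no neighborhood in $V$ on which $F$ is smooth.

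\begin{theorem}\label{T:Local}
Let $F$ be a boundary map with discrete fibers between smoothly bounded domains in $\C^n$, and let $p\in S$. If $u$ is smooth and strictly plurisubharmonic near $p$, then $u|_S$ does not have a local maximum at $p$.
\end{theorem}

Thus $S$ is empty or a local maximum set, in the terminology of \cite{Slo86}. In particular, $S$ has no isolated points, and it misses every open piece of $b\Omega$ whose points are local peak points for plurisubharmonic functions. Being local, the theorem applies equally to domains in complex manifolds.

Fefferman \cite{Fef74} proved smooth extension for biholomorphisms of strictly pseudoconvex domains. Bell and Ligocka \cite{BL80,Bel81} derived it from global regularity of the Bergman projection. Their method was extended to proper maps of pseudoconvex domains by Bell and Catlin \cite{BC82} and by Diederich and Forn\ae ss \cite{DF82}. Regularity of the projection follows from plurisubharmonicity conditions on a defining function, by work of Boas and Straube \cite{BS91} and, on forms, of Herbig and McNeal \cite{HM06}. It fails in general, as Barrett \cite{Bar84} and Christ \cite{Chr96} showed. Continuous CR maps are known to be regular between pseudoconvex hypersurfaces of finite type \cite{BC88} and, by a theorem of Diederich and Pinchuk \cite{DP03}, between real-analytic hypersurfaces of finite type. The latter result is the closest to ours. It implies the analogue of Theorem \ref{T:Main} for real-analytic boundaries, but its proof rests on Segre varieties and on finite type, neither of which is available here.

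Our starting point is the same as Bell's: if $J=\det F'$, then the functions $(\varphi\circ F)J$, $\varphi$ smooth, can be paired with all holomorphic functions of polynomial growth. This requires a distance estimate, which we prove without pseudoconvexity. To deduce smoothness from such a pairing, one would like a holomorphic vector field which agrees closely with the tangential field $T$ transverse to the complex tangent space; compare \cite{Bar86,BS91,HM06}. In general, the accuracy needed for $k$ derivatives is available only on neighborhoods which shrink as $k$ grows.

We therefore treat the whole family $h_\xi=e^{\xi\cdot F}J$ at once, use a different constant vector field for each $\xi$, and average over $\xi$ against a Gaussian. At a given point $z$, only those $\xi$ which correspond to the value $F(z)$ contribute appreciably to the average. This holds for all derivatives of $h_\xi$, however large the derivatives of $F$ may be. Hence each field has to be accurate only near one point. Cut-off functions cause a second error, which is exponentially small in $\xi$ if we work at a peak point of the singular set. Taking $|\xi|$ proportional to the logarithm of the distance to the boundary turns this gain into smoothness. No $\bar\partial$-equation is solved.

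Section \ref{S:Prelim} fixes notation and recalls some standard facts. Section \ref{S:Est} contains the distance estimate and the estimate for the family $h_\xi$, Proposition \ref{P:Main}. The theorems and the corollary are proved in Section \ref{S:Proof}.

\section{Preliminaries}\label{S:Prelim}

We write $\delta$ and $\delta'$ for the distances to $b\Omega$ and $b\Omega'$, and $x\cdot y=\sum x_iy_i$. The $L^2$-norm over the part of a set $E$ inside the domain under consideration is $\|\cdot\|_E$, and $A^2$ denotes the square-integrable holomorphic functions. The symbols $\lesssim$ and $\approx$ indicate inequalities up to constant factors.

Given $x_1,\dots,x_m\in\C^N$, there is a unit vector $\lambda$ such that
\begin{align}\label{E:lambda}
|\lambda\cdot x_i|\geq c|x_i|,\qquad 1\leq i\leq m,
\end{align}
where $c=c(m,N)>0$. Indeed, for small $c$ each inequality fails only on a small part of the sphere.

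Let $F:V\to\ov{\Omega'}$ be a boundary map, and let $p\in V\cap b\Omega$ be isolated in its fiber. Choose a small ball $B$ about $p$ whose closure contains no other point of this fiber. Then choose a small ball $B'$ about $F(p)$ which misses $F(bB\cap\ov\Omega)$. We call $W=B\cap F^{-1}(B')$ a \emph{normal neighborhood} of $p$. The map $F:W\to B'\cap\ov{\Omega'}$ is proper, and $D=B\cap\Omega$ and $D'=B'\cap\Omega'$ are Lipschitz domains. In the situation of Theorem \ref{T:Main} we also allow $W=\ov\Omega$, $D=\Omega$, $D'=\Omega'$.

In both cases $F:W\cap\Omega\to D'$ is a branched covering of some degree $m$. We denote the preimages of $\zeta$, repeated according to multiplicity, by $G_1(\zeta),\dots,G_m(\zeta)$. For a normal neighborhood of $p$ the degree depends only on $p$, and we call it the multiplicity $m(p)$. Suppose all fibers are discrete. By properness, the multiplicities of the points of $W$ over a boundary point $\zeta$ then add up to $m$, and the unordered tuple $\{G_i(\zeta)\}$ is continuous up to the boundary.

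Note that $J=\det F'$ belongs to $A^2(W\cap\Omega)$. For $g\in A^2(W\cap\Omega)$ set
\[
F_*g=\sum_{i=1}^m(g\circ G_i)\det G_i'.
\]
This function is holomorphic off the critical values and square-integrable, so it belongs to $A^2(D')$. A change of variables gives
\begin{align}\label{E:trace}
\int_{D'}\varphi\,\ov{F_*g}=\int_{W\cap\Omega}(\varphi\circ F)J\,\ov g,
\qquad \|w\,F_*g\|\leq\sqrt m\,\|(w\circ F)g\|
\end{align}
for $\varphi\in L^2(D')$ and bounded $w$.

We use Hopf's lemma in the form that a negative subharmonic function is at most $-c\delta$ near a compact piece of smooth boundary. We also use Bell's lemma \cite{Bel81}: if $\varphi\in C^\infty(\ov\Omega)$, and $g\in A^2(U\cap\Omega)$ for a neighborhood $U$ of $\supp\varphi$, then
\begin{align}\label{E:Bell}
\Bigl|\int_\Omega\varphi\,\ov g\Bigr|\leq C_l\|\varphi\|_{C^l}\|\delta^lg\|_{\supp\varphi},\qquad l=0,1,2,\dots.
\end{align}
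To see this, take a defining function $r$ and a $(1,0)$ vector field $L$ with $Lr=1$ near $b\Omega$. Write $r^j=L(r^{j+1})/(j+1)$ there, and integrate by parts $l$ times, using $L\ov g=0$.

\section{Basic Estimates}\label{S:Est}

We begin with the distance estimate. On pseudoconvex domains it follows from the exhaustion functions of Diederich and Forn\ae ss \cite{DF77}. In general these do not exist, and we replace the boundary distance by a larger function. For a bounded domain $D$ with boundary distance $\delta_D$, let
\[
d(z)=\inf\bigl\{|f(z)|^{-1/l}\;:\;l\in\{1,2,\dots\},\ f\text{ holomorphic on }D,\ |f|\leq\delta_D^{-l}\bigr\}.
\]
Then $\delta_D\leq d\leq\max\delta_D$, and every holomorphic function bounded by $\delta_D^{-l}$ is bounded by $d^{-l}$. The gluing in the next proof is of the kind used by Demailly \cite{Dem87} and Harrington \cite{Har08} on pseudoconvex domains.

\begin{lemma}\label{L:DF}
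Let $D\ssubset\C^n$ be a Lipschitz domain. Then $d$ is locally Lipschitz with constant $1$. There exist $\eta>0$ and a continuous, negative, plurisubharmonic function $\rho$ on $D$ with $-\rho\lesssim d^\eta$.
\end{lemma}

\begin{proof}
Let $|f|\leq\delta_D^{-l}$ and $0<t<1$. By Cauchy's estimate and the definition of $d$, the derivatives of $f$ in a unit direction $\lambda$ satisfy $|\partial_\lambda^jf|/j!\leq t^{-j}(1-t)^{-l}d^{-l-j}$. Summing the Taylor series gives
\[
|f(x)|\leq\bigl((1-t)d(z)\bigr)^{-l}\Bigl(1-\frac{|x-z|}{t\,d(z)}\Bigr)^{-1}
\]
for $|x-z|<\min\{\delta_D(z),t\,d(z)\}$. Applying this to high powers of $f$ removes the last factor. Letting $t$ decrease to $|x-z|/d(z)$, we get $d(x)\geq d(z)-|x-z|$. This proves the first claim. It follows that $-\log d$, a continuous supremum of plurisubharmonic functions, is plurisubharmonic.

Cover $\ov D$ by finitely many balls $B_i$, and choose vectors $\nu_i$, $|\nu_i|\leq1$, such that $z+s\nu_i\in D$ and $\delta_D(z+s\nu_i)\gtrsim s$ for $z\in D\cap2B_i$ and $0<s\leq s_0$. By the first claim, $d(z+s\nu_i)\approx d(z)+s$. Take $\chi_i\in C_c^\infty(2B_i)$ equal to $1$ on $B_i$, and set
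\[
u_s(z)=\max_{i:\,z\in2B_i}\Bigl\{\log\frac{s}{d(z+s\nu_i)}+A_1\chi_i(z)\Bigr\}+A_2|z|^2-A_3.
\]
If $A_1$ is large, the $i$-th term does not realize the maximum outside $\supp\chi_i$. For suitable $A_2,A_3$, the function $u_s$ is therefore continuous and plurisubharmonic on $D$, and
\[
-A\leq u_s+\log(1+d/s)\leq-1
\]
with $A$ independent of $s$.

Choose $\epsilon$ with $\log(1/2\epsilon)>2(A+1)$, and let $s_j=s_0\epsilon^j$ and $\rho_j=2^{-j}u_{s_j}$. Then $\rho_j\geq-2^{-j}(A+1)$ where $d\leq s_j$, and $\rho_j<\rho_{j-1}$ where $s_{j-1}/2\leq d\leq s_{j-1}$. Hence
\[
\rho(z)=\max\{\rho_j(z)\;:\;j=0\text{ or }d(z)<s_{j-1}\}
\]
is locally a maximum of finitely many negative, continuous, plurisubharmonic functions. It satisfies the estimate with $\eta=\log2/\log(1/\epsilon)$.
\end{proof}

\begin{proposition}\label{P:Dist}
Let $F$ and $W$ be as in Section \ref{S:Prelim}, and let $K\subset W$ be compact. There exists $\kappa\geq1$ such that, for all $z\in K\cap\Omega$ close enough to $b\Omega$,
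\begin{align}
&\delta(z)^\kappa\leq\delta'(F(z))\leq\delta(z)^{1/\kappa},\label{E:dist}\\
&\sup_{B(z,t)}|J|>t^\kappa\quad\text{for }0<t\leq\delta(z)/2.\label{E:Jlow}
\end{align}
\end{proposition}

\begin{proof}
Let $d,\rho$ and $d',\rho'$ belong to $D$ and $D'$, with a common exponent $\eta$, and write $\zeta=F(z)$. Hopf's lemma, applied to $\max_i\rho\circ G_i$ and to $\rho'\circ F$, gives
\begin{align}\label{E:Hopf}
\delta'(\zeta)\lesssim d(z)^\eta,\qquad\delta(z)\lesssim d'(\zeta)^\eta.
\end{align}
A holomorphic function $f$ on $D$ with $|f|\leq1$ satisfies $|\nabla f|\lesssim1/d$. Since $d$ is Lipschitz,
\begin{align}\label{E:osc}
|f(x)-f(z)|\lesssim|x-z|/d(z)\qquad\text{for }|x-z|<\delta_D(z);
\end{align}
the case $|x-z|\geq d(z)/2$ is trivial. Apply this to $F$, and let $x$ tend to the boundary point nearest to $z$. We get $\delta'(\zeta)\lesssim\delta(z)/d(z)$, so $\delta'(\zeta)^{1+1/\eta}\lesssim\delta(z)$ by \eqref{E:Hopf}.

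Next apply \eqref{E:osc} on $D'$ to the bounded holomorphic function $\prod_i\lambda\cdot(z-G_i)$, which vanishes at $\zeta$. Choosing $\lambda$ by \eqref{E:lambda}, we obtain
\begin{align}\label{E:roots}
\min_i|z-G_i(y)|^m\lesssim|y-\zeta|/d'(\zeta)\qquad\text{for }|y-\zeta|<\delta'(\zeta).
\end{align}
As $y$ tends to the boundary point nearest to $\zeta$, all $G_i(y)$ tend to $b\Omega$. Thus $\delta(z)^m\lesssim\delta'(\zeta)/d'(\zeta)$, and $\delta(z)^{m+1/\eta}\lesssim\delta'(\zeta)$. This proves \eqref{E:dist}.

Finally, \eqref{E:roots} shows that $F(B(z,t))$ contains a ball of radius $ct^m\delta'(\zeta)$. Comparing volumes and using \eqref{E:dist} gives \eqref{E:Jlow}, after increasing $\kappa$.
\end{proof}

The rest of this section concerns one domain near one boundary point, which we take to be the origin. Let $B_j=B(0,j\varrho)$, with $\varrho$ small. After a unitary change of coordinates, $\Omega$ is given in $B_8$ by
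\[
y_n>\phi(z_1,\dots,z_{n-1},x_n),\qquad z_n=x_n+iy_n,\qquad|\nabla\phi|\leq\tfrac1{10}.
\]
Set $\theta=\arctan\phi_{x_n}$ and $\partial_n=\partial/\partial z_n$. For $|\vartheta|\leq\frac1{10}$, the vector $\nu=(0,\dots,0,ie^{i\vartheta})$ points into $\Omega$, and $\delta(z+s\nu)\approx\delta(z)+s$ for $z\in\Omega\cap B_3$ and small $s\geq0$. The following inequality of G\aa rding type measures the cost of using the constant angle $\vartheta$ in place of $\theta$.

\begin{lemma}\label{L:Gar}
Let $k\geq1$, let $\chi\in C^\infty(\ov\Omega)$ be non-negative, and let $U\subset\ov\Omega\cap B_1$ be a relative neighborhood of $\supp\chi$. For $h\in A^2(\Omega\cap B_4)$ and small $a>0$ set
\[
H=\min(\delta,a)^k|\partial_n^kh|.
\]
For each $|\vartheta|\leq\frac1{10}$ there exists $g\in A^2(\Omega\cap B_2)$ such that
\begin{gather}
\sup\delta^{2k+n}|g|\lesssim a^{2k}\|h\|,\qquad\|g\|^2_{\supp\chi}\lesssim\|H\|_U^2+a^k\|h\|^2,\label{E:g}\\
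\int\chi H^2\lesssim\Bigl|\int\chi h\ov g\Bigr|+\int\chi|\theta-\vartheta|H^2+a^{1/2}\|H\|_U^2+a^{k-n}\|h\|^2.\label{E:Gar}
\end{gather}
The constants are independent of $h$, $\vartheta$ and $a$.
\end{lemma}

\begin{proof}
Write $\mathcal E$ for the sum of the last two terms of \eqref{E:Gar}. Let $X=-ie^{i\vartheta}\partial_n$, which acts on holomorphic functions as minus the real derivative $\partial_\nu$. With $K(s)=s^{2k-1}e^{-s}/(2k-1)!$, define
\[
v(z)=\int_0^{a^{-1/2}}h(z+as\nu)K(s)\,ds,\qquad v_j=(aX)^jv,\qquad g=v_{2k}.
\]
Cauchy's estimates give the first part of \eqref{E:g}.

Integration by parts in $s$ turns $aX$ into $d/ds$ acting on $K$. This shows that $v_j\in A^2(\Omega\cap B_3)$ for $j\leq2k$. The terms from the upper endpoint involve $h$ only near $z+a^{1/2}\nu$ and carry the factor $e^{-a^{-1/2}}$. They and their derivatives are thus $O(a^l\|h\|)$ for every $l$. Writing $\equiv$ for equality up to such terms, we have
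\begin{align}
h&\equiv(1+aX)^{2k}v=\sum_{j=0}^{2k}\binom{2k}{j}v_j,\label{E:hv}\\
v_j(z)&\equiv\int_0^{a^{-1/2}}\bigl((aX)^kh\bigr)(z+as\nu)K^{(j-k)}(s)\,ds,\qquad k\leq j\leq2k.\label{E:vh}
\end{align}

We first compare $H^2$ with $E=\sum_{j=k}^{2k}|v_j|^2$. Since $|K^{(j-k)}(s)|\lesssim s^{k-1}e^{-s/2}$, the integral in \eqref{E:vh} is dominated by
\[
\int_0^{a^{-1/2}}H(z+as\nu)\Bigl(e^{-s/3}+\frac1{s+\delta(z)/a}\Bigr)ds.
\]
By the inequalities of Minkowski and Hardy on real lines parallel to $\nu$, this operator on $H$ is bounded in $L^2$, uniformly in $a$. It moves points by at most $a^{1/2}$. So, for a non-negative Lipschitz function $c$ with compact support in $U$,
\begin{align}\label{E:EH}
\int cE\lesssim\int cH^2+a^{1/2}\|H\|_U^2+a^k\|h\|^2.
\end{align}
In particular, $\int_{U'}E\lesssim\|H\|_U^2+a^k\|h\|^2$ for a fixed relative neighborhood $U'\ssubset U$ of $\supp\chi$. This completes the proof of \eqref{E:g}.

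Conversely, by \eqref{E:hv}, $(aX)^kh$ is a linear combination of $v_k,\dots,v_{2k}$ and of $(aX)^iv_{2k}$, $1\leq i\leq k$, up to endpoint terms. Cauchy's estimates then bound $H(z)^2$ by a multiple of the mean of $E$ over the ball about $z$ of radius $\frac12\min(\delta(z),a)$, again up to endpoint terms. Therefore
\begin{align}\label{E:HE}
\int\chi H^2\lesssim\int\chi E+\mathcal E.
\end{align}
The derivatives of order less than $k$ are estimated by Taylor's formula along the segment from $z+a^{1/2}\nu$ to $z$. As $|X^jv(z+a^{1/2}\nu)|\lesssim a^{-(j+n)/2}\|h\|$, it gives
\begin{align}\label{E:low}
a^i\|v_{k-i}\|_{\supp\chi}\lesssim a^{1/2}\|v_k\|_{U'}+a^{(k-n+1)/2}\|h\|,\qquad1\leq i\leq k.
\end{align}

Now consider the real vector field $T=\partial/\partial x_n+\phi_{x_n}\partial/\partial y_n$. It is tangential and divergence free. On holomorphic functions $T=\tau X$, where $\tau=ie^{-i\vartheta}(1+i\phi_{x_n})$. Set $\sigma=-\tau/\ov\tau=e^{2i(\theta-\vartheta)}$. For $i,j<2k$ and smooth $c$ supported in $B_1$, integration by parts along $T$ yields
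\[
\int c\,v_i\,\ov{v_{j+1}}=\int c\sigma\,v_{i+1}\ov{v_j}-a\int T(c/\ov\tau)\,v_i\ov{v_j}.
\]
This and the integration by parts below are justified by replacing $v$ with $v(\cdot+s\nu)$ and letting $s\to0$. Given $0\leq j\leq2k$, let $l=\lfloor k-j/2\rfloor$. Moving $l$ derivatives off $g$, we get
\[
\int\chi v_j\ov g=\int\chi\sigma^lv_{j+l}\ov{v_{2k-l}}+\sum_{i=1}^la^i\int c_i\,v_{j+l-i}\ov{v_{2k-l}},
\]
with bounded $c_i$ supported in $\supp\chi$. Both $j+l$ and $2k-l$ are at least $k$, so the sum is $O(\mathcal E)$ by \eqref{E:low}. Replacing $\sigma^l$ by $1$ costs $O(\int\chi|\theta-\vartheta|E)$.

For even $j$, what remains is $\int\chi|v_{k+j/2}|^2$. For odd $j$ it is $\int\chi v_i\ov{v_{i+1}}$ with $i=j+l\geq k$, and
\[
2\re\int\chi v_i\ov{v_{i+1}}=-a\int\chi\,\partial_\nu|v_i|^2\geq a\int(\partial_\nu\chi)|v_i|^2\geq-C\mathcal E,
\]
because $\nu$ points inward. Summing over $j$ as in \eqref{E:hv} gives
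\[
\int\chi E\leq\re\int\chi h\ov g+C\int\chi|\theta-\vartheta|E+C\mathcal E.
\]
Together with \eqref{E:EH} and \eqref{E:HE}, this proves \eqref{E:Gar}.
\end{proof}

The term containing $\theta-\vartheta$ will be removed by averaging. For $M\geq1$, let $d\gamma_M=(\pi M)^{-N}e^{-|\xi|^2/M}dV(\xi)$ on $\C^N$. Recall from \cite{Brg61} that entire functions satisfy
\begin{align}\label{E:Fock}
|u(\xi)|^2\leq e^{|\xi|^2/M}\int|u|^2d\gamma_M.
\end{align}
For a finite set $Z\subset\C^N$, let $\mathcal P_k(Z)$ be the space of functions $\sum_{x\in Z}P_x(\xi)e^{\xi\cdot x}$, where the $P_x$ are polynomials of degree at most $k$.

\begin{lemma}\label{L:Gauss}
If $Z$ has at most $m$ points, $u\in\mathcal P_k(Z)$ and $\epsilon^2M\geq1$, then
\[
\int_{\{\dist(\ov\xi/M,Z)\geq\epsilon\}}|u|^2d\gamma_M\leq\frac{C}{\epsilon^2M}\int|u|^2d\gamma_M,
\]
where $C$ depends only on $k$, $m$ and $N$.
\end{lemma}

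\begin{proof}
By scaling we may assume that $M=1$, $\epsilon\geq1$ and $\int|u|^2d\gamma_1=1$. It suffices to show that
\[
|u(\xi)|e^{-|\xi|^2/2}\leq Cr^{-N-1}\qquad\text{if }r=\dist(\ov\xi,Z)\geq1.
\]
The map $u\mapsto u(\xi+\xi_0)e^{-\xi\cdot\ov\xi_0-|\xi_0|^2/2}$ preserves the norm and replaces $Z$ by $Z-\ov\xi_0$. So we need only consider $\xi=0$. By \eqref{E:lambda} there is a unit vector $\lambda$ with $|\lambda\cdot x|\gtrsim r$ for all $x\in Z$. Let
\[
Q(t)=1-\prod_{x\in Z}\Bigl(1-\frac t{\lambda\cdot x}\Bigr)^{k+1}.
\]
Then $u=Q(\partial_\lambda)u$, and hence $u=Q(\partial_\lambda)^{N+1}u$. The coefficients of $Q$ are $O(1/r)$, and the derivatives of $u$ at $0$ up to any fixed order are bounded, by \eqref{E:Fock}. The claim follows.
\end{proof}

We can now prove the central estimate.

\begin{proposition}\label{P:Main}
Let $0<R_1<R_2<R$. Let $h_\xi(z)$ be holomorphic in $(z,\xi)\in(\Omega\cap B_4)\times\C^N$, with $\|h_\xi\|\lesssim e^{R|\xi|}$. Assume the following.
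\begin{itemize}
\item[(a)] For almost every $z$ there is a set $Z(z)$ of at most $m$ points such that $\xi\mapsto\partial_n^kh_\xi(z)$ belongs to $\mathcal P_k(Z(z))$ for all $k$.
\item[(b)] There is a uniformly continuous function $\vartheta:\C^N\to[-\frac1{10},\frac1{10}]$ such that, for all $k$ and $\epsilon>0$, the bound $|\partial_n^kh_\xi(z)|\leq C_{k,\epsilon}e^{R|\xi|}$ holds on
\[
Y_\epsilon=\{z\in\Omega\cap B_1\;:\;|\theta(z)-\vartheta(x)|\geq\epsilon\text{ for some }x\in Z(z)\}.
\]
\item[(c)] There are $\chi_0,\chi_1,\ldots\in C^\infty(\ov\Omega)$, with values in $[0,1]$ and support in $B_1$, such that $\chi_0=1$ near $0$, $\chi_{i+1}=1$ near $\supp\chi_i$, and
\[
\Bigl|\int\chi_ih_\xi\ov g\Bigr|\leq C_{i,l}\bigl(e^{R|\xi|}\sup\delta^l|g|+e^{R_1|\xi|}\|g\|_{\supp\chi_i}\bigr)
\]
for all $i$, $l$, $\xi$ and $g\in A^2(\Omega\cap B_2)$.
\end{itemize}
Then there exist a neighborhood $U_0$ of $0$ and $\beta>0$, both independent of $k$, such that for every $k\geq1$
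\begin{align}\label{E:Main}
|\nabla^kh_\xi(z)|\leq C_k\,\delta(z)^{-k-2n}e^{R_2|\xi|}
\end{align}
whenever $z\in\Omega\cap U_0$ and $|\xi|\leq2\beta k\log(1/\delta(z))$.
\end{proposition}

\begin{proof}
Fix $k$; constants may depend on it, but not on $a$, $M$ or $\xi$. Let $H_\xi=\min(\delta,a)^k|\partial_n^kh_\xi|$. For $i<2k$, apply Lemma \ref{L:Gar} to $h_\xi$ and $\chi_i$, with the angle $\vartheta(\ov\xi/M)$. Estimate the pairing with $g$ by (c), \eqref{E:g} and the inequality
\[
e^{R_1|\xi|}\|g\|\leq a^{-1/2}e^{2R_1|\xi|}+a^{1/2}\|g\|^2.
\]
With $\Phi(\xi)=a^{k-n}e^{2R|\xi|}+a^{-1/2}e^{2R_1|\xi|}$, the result is
\begin{align}\label{E:each}
\int\chi_iH_\xi^2\lesssim\int\chi_i\bigl|\theta-\vartheta(\ov\xi/M)\bigr|H_\xi^2+a^{1/2}\int\chi_{i+1}H_\xi^2+\Phi(\xi).
\end{align}
We integrate this against $d\gamma_M$. Set $I_i=\iint\chi_iH_\xi^2\,dV\,d\gamma_M$. By Cauchy's estimates,
\begin{align}\label{E:finite}
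I_i\lesssim\int\|h_\xi\|^2d\gamma_M\lesssim\int e^{2R|\xi|}d\gamma_M<\infty.
\end{align}

Consider the first term on the right of \eqref{E:each}. Given $\epsilon>0$, choose $\epsilon'$ such that $\vartheta$ varies by less than $\epsilon$ over distances less than $\epsilon'$. If $z\notin Y_\epsilon$ and $\dist(\ov\xi/M,Z(z))<\epsilon'$, then $|\theta(z)-\vartheta(\ov\xi/M)|\leq2\epsilon$. For the remaining $\xi$ we use Lemma \ref{L:Gauss} with $z$ fixed, and on $Y_\epsilon$ we use (b). The integral of this term is thus at most
\[
\Bigl(2\epsilon+\frac C{\epsilon'^2M}\Bigr)I_i+C_\epsilon\,a^{2k}\int e^{2R|\xi|}d\gamma_M.
\]
Fix $\epsilon$ small, and then $M_0$ large. For $M\geq M_0$ the multiple of $I_i$ can be absorbed, and we get
\[
I_i\lesssim a^{1/2}I_{i+1}+\int\Phi\,d\gamma_M,\qquad0\leq i<2k.
\]
Iterating, and using \eqref{E:finite} for $I_{2k}$, we conclude that
\[
I_0\lesssim\int\Phi\,d\gamma_M\lesssim M^N\bigl(a^{k-n}e^{MR^2}+a^{-1/2}e^{MR_1^2}\bigr).
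\]

Let $z$ be so close to $0$ that $\chi_0=1$ on $B(z,\delta(z)/2)$. Take $a=\delta(z)$ and $M=M_0+|\xi|/R_1$. The mean value inequality on this ball and \eqref{E:Fock} give
\begin{align}\label{E:normal}
|\partial_n^kh_\xi(z)|\lesssim\delta(z)^{-k-2n}\bigl(\delta(z)^{k/2}e^{C_1|\xi|}+e^{R_2|\xi|}\bigr),\qquad C_1=R+R^2/R_1.
\end{align}
If $\delta(z)$ is too large to serve as $a$, then \eqref{E:normal} follows directly from Cauchy's estimates.

For $|\alpha|=k$, Cauchy's estimates bound $\partial_n^k\partial^\alpha h_\xi$ by $\delta^{-k}$ times the right side of \eqref{E:normal}. Integrating $k$ times in $y_n$, starting at a fixed depth, shows that $\partial^\alpha h_\xi$ satisfies \eqref{E:normal} too, on a smaller neighborhood independent of $k$. This gives \eqref{E:Main} with $\beta=1/(4C_1)$.
\end{proof}

\section{The Proof}\label{S:Proof}

Parts I and II prove Theorem \ref{T:Local}. Part III supplies the discreteness of fibers which is needed to apply it to Theorem \ref{T:Main}.

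\medskip
\noindent{\bf I. Reduction to a peak point in the target.}
\medskip

Let $F$ be as in Theorem \ref{T:Local}, and suppose that a smooth, strictly plurisubharmonic function $u$ has a local maximum on $S$ at $p_0$. Subtracting a small multiple of $|z-p_0|^2$, we may assume that the maximum is strict. We first move to a point near which the multiplicity is constant on $S$.

Let $j$ be the largest integer such that $m(z)\geq j$ for all $z\in S$ near $p_0$. On a small normal neighborhood of $p_0$, of degree $m$, define
\[
w(z)=\sum_{I}\prod_{i\in I}|z-G_i(F(z))|,
\]
where $I$ runs over the subsets of $\{1,\dots,m\}$ with $m-j$ elements. Then $w$ is continuous, $\log w$ is plurisubharmonic in $\Omega$, and $w(z)>0$ if and only if $m(z)\leq j$.

Let $B$ be a small ball about $p_0$. By the choice of $j$, there is a point of $S\cap B$ at which $w>0$ and $u>\sup_{S\cap bB}u$. Hence, for small $\epsilon>0$, the function $u+\epsilon\log w$ attains its maximum over $S\cap\ov B$ at a point $p_1\in B$, and $m(p_1)=j$. For small $\epsilon'>0$, the function
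\[
u_1=u+\epsilon\log w-\epsilon'|z-p_1|^2
\]
is continuous near $p_1$ and plurisubharmonic in $\Omega$ there. It has a strict local maximum on $S$ at $p_1$.

Let $W_1$ be a small normal neighborhood of $p_1$, lying over a ball $B'$. Its degree is $j$, so every point of $S\cap W_1$ is the only point of $W_1$ in its fiber. In particular, \emph{$F$ is injective on $S\cap W_1$.} The set $S'=F(S\cap W_1)$ is closed in $B'$. The function $\zeta\mapsto\max\{u_1(z):z\in W_1,\ F(z)=\zeta\}$ is continuous on $B'\cap\ov{\Omega'}$ and plurisubharmonic in the interior, and it has a strict maximum on $S'$ at $F(p_1)$.

Translate this function slightly in the normal direction, mollify it, and add a small multiple of $|\zeta|^2$. We obtain a smooth, strictly plurisubharmonic function with a local maximum on $S'$ at some point $q=F(p)$, $p\in S\cap W_1$. Its Taylor expansion provides a holomorphic polynomial $P$ with $P(q)=0$ and $\re P\leq-c|\zeta-q|^2$ on $S'$ near $q$. For large $R_0$, the embedding
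\[
\iota(\zeta)=\bigl(\zeta-q,\,R_0+P(\zeta)\bigr)\in\C^{n+1}
\]
therefore satisfies
\begin{align}\label{E:peak}
|\iota(q)|=R_0,\qquad|\iota(\zeta)|<R_0\quad\text{for }\zeta\in S'\setminus\{q\}\text{ near }q.
\end{align}
We shall reach a contradiction by showing that $F$ is smooth near $p$.

\medskip
\noindent{\bf II. Smoothness near the peak point.}
\medskip

Take $p$ as the origin of Section \ref{S:Est}, with $\ov{B_4}\cap\ov\Omega\subset W_1$. We apply Proposition \ref{P:Main} to
\[
h_\xi=e^{\xi\cdot\iota(F)}J,\qquad\xi\in\C^{n+1},
\]
with $R>\sup_{\Omega'}|\iota|$. Condition (a) holds with $Z(z)=\{\iota(F(z))\}$.

The map $\iota\circ F$ is continuous and injective on the compact set $S\cap\ov{B_1}$. By Tietze's theorem there is a continuous, compactly supported $\vartheta$, $|\vartheta|\leq\frac1{10}$, with $\vartheta\circ\iota\circ F=\theta$ on this set. The closure of $Y_\epsilon$ then misses $S$, so every derivative of $F$ is bounded on $Y_\epsilon$. This gives (b).

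For (c), choose a small normal neighborhood $W\subset B_1$ of $p$, lying over a ball $B(q,5r)$, and let $t=|F-q|$ on $W$. By \eqref{E:peak}, there exist $0<R_1<R_0$ and a neighborhood $O\ssubset W$ of the compact set $S\cap\{r\leq t\leq4r\}$ on which $|\iota\circ F|<R_1$. Smoothing $t$ inside $O$, we obtain a continuous function $\tilde t$ on $W$ which equals $t$ outside $O$, is smooth on $\{r<t<4r\}$, and satisfies $t-r<\tilde t\leq t$.

Choose smooth, non-increasing functions $\varphi_i$, equal to $1$ on $(-\infty,2r]$ and to $0$ near $[3r,\infty)$, with $\varphi_{i+1}=1$ near $\supp\varphi_i$. Then $\chi_i=\varphi_i(\tilde t)$ is smooth and has compact support in $W$. The difference $\chi_i-\varphi_i(t)$ vanishes outside $O\cap\supp\chi_i$, so
\[
\Bigl|\int\bigl(\chi_i-\varphi_i(t)\bigr)h_\xi\ov g\Bigr|\lesssim e^{R_1|\xi|}\|g\|_{\supp\chi_i}.
\]
By \eqref{E:trace}, Bell's lemma on $\Omega'$ with an order $l'\geq\kappa l$, and \eqref{E:dist},
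\begin{align*}
\Bigl|\int_W\varphi_i(t)h_\xi\ov g\Bigr|
&=\Bigl|\int_{\Omega'}\varphi_i(|\zeta-q|)e^{\xi\cdot\iota(\zeta)}\,\ov{F_*g}\Bigr|\\
&\lesssim e^{R|\xi|}\bigl\|(\delta'\circ F)^{l'}g\bigr\|_{\{t\leq3r\}}\lesssim e^{R|\xi|}\sup\delta^l|g|.
\end{align*}
Thus (c) holds. Fix $R_1<R_2<R_3<R_0$. We now have \eqref{E:Main}, and we may assume that $|\iota\circ F|>R_3$ on $\Omega\cap U_0$. Set $\mu=\beta(R_3-R_2)$.

Let $z\in\Omega\cap U_0$ be close to the boundary, and write $\delta=\delta(z)$ and $x=\iota(F(z))$. For $|\alpha|=k$, the function $e^{-\xi\cdot x}\partial^\alpha h_\xi(z)$ is a polynomial in $\xi$ of degree at most $k$. By \eqref{E:Main}, it is $O(\delta^{\mu k-k-2n})$ on the unit ball about the point $\beta k\log(1/\delta)\,\ov x/|x|$. Re-expanding about $\xi=0$ costs only a power of $\log(1/\delta)$, so its coefficients are $O(\delta^{\mu k-k-2n-1})$. For a polynomial $Q$, the function $(Q\circ F)J$ is a linear combination of $\xi$-derivatives of $h_\xi$ at $\xi=0$. Hence
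\[
\bigl|\nabla^k\bigl((Q\circ F)J\bigr)\bigr|\leq C_{k,Q}\,\delta^{\mu k-k-2n-1}\qquad\text{on }\Omega\cap U_0.
\]
Integration in $y_n$ shows that the derivatives of $(Q\circ F)J$ of order less than $\min(k,\mu k-2n-1)$ are bounded near $p$. Since $\mu$ and $U_0$ do not depend on $k$, all the functions $(Q\circ F)J$ are smooth on one fixed neighborhood of $p$ in $\ov\Omega$.

It remains to divide by $J$. This step goes back to \cite{BC82,DF82}; we include a short argument. If $f$ and $v$ are holomorphic and $\partial=\partial/\partial z_s$, then
\[
l!\,v^2(\partial f)^l=\sum_{i=0}^l(-1)^i\binom li(vf^i)\,\partial^l(vf^{l-i}).
\]
To verify this at a point $z$, expand $\partial^l\bigl(v(f-f(z))^l\bigr)(z)$ and multiply by $v(z)$. So if $vf^l$ is smooth up to the boundary for all $l\geq0$, the same is true of $v^2(\partial f)^l$.

Let $f$ be a derivative of order $k$ of a component of $F$. By induction, $J^{2^k}f^l$ is bounded on a fixed neighborhood of $p$, for every $l$. Given $z$, use \eqref{E:Jlow} to find $z_1$ with $|z_1-z|<\delta(z)^{k+2}$ and $|J(z_1)|>\delta(z)^{\kappa(k+2)}$. Since $|\nabla f|\lesssim\delta^{-k-1}$,
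\[
|f(z)|\leq|f(z_1)|+C\leq C_l\,\delta(z)^{-2^k\kappa(k+2)/l}.
\]
Taking $l$ large, we see that every derivative of $F$ is $O(\delta^{-1/2})$ near $p$. Integrating once, every derivative is bounded there. So $p\notin S$, a contradiction. This proves Theorem \ref{T:Local}.\qed

\medskip
\noindent{\bf III. Finiteness of the fibers.}
\medskip

Now let $F$ be as in Theorem \ref{T:Main}. A priori, $F$ might collapse a continuum in $b\Omega$ to a point. We exclude this by applying Proposition \ref{P:Main} on $\Omega'$.

\begin{lemma}\label{L:Fin}
Let $q\in b\Omega'$ and $R_0>0$, and suppose that $|z|<R_0$ on $S\setminus F^{-1}(q)$. Then there exist $R_4<R_0$ and a neighborhood $U'$ of $q$ such that $F$ is at most $m$-to-one on
\[
V=\{z\in\ov\Omega\;:\;|z|>R_4,\ F(z)\in U'\}.
\]
\end{lemma}

\begin{proof}
Use the coordinates of Section \ref{S:Est} for $\Omega'$ at $q$. Let $R>R_0+\sup_\Omega|z|$ and
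\[
h_\xi=F_*(e^{\xi\cdot z})=\sum_{i=1}^me^{\xi\cdot G_i}\det G_i',\qquad\xi\in\C^n.
\]
At regular values $\zeta$, condition (a) holds with $Z(\zeta)=F^{-1}(\zeta)$. Let $\vartheta$ be a continuous, compactly supported extension of $\theta\circ F$ from $F^{-1}(\ov{B_1})$, with $|\vartheta|\leq\frac1{10}$. Then $Y_\epsilon$ is empty, so (b) holds.

Choose nested cut-off functions $\chi_i\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$. The compact set $S_0=S\cap F^{-1}(\ov{B_1}\setminus B_{1/2})$ lies in a ball $\{|z|<R_1\}$ with $0<R_1<R_0$. Let $\psi$ be smooth, supported in this ball, and equal to $1$ near $S_0$. Near each point of $S\setminus S_0$ the function $\chi_i\circ F$ is constant. Hence $(1-\psi)(\chi_i\circ F)$ is smooth on $\ov\Omega$. By \eqref{E:trace},
\[
\int_{\Omega'}\chi_ih_\xi\ov g=\int_\Omega\bigl(\psi+(1-\psi)\bigr)(\chi_i\circ F)\,e^{\xi\cdot z}\,\ov{(g\circ F)J}.
\]
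The part with $\psi$ is $O(e^{R_1|\xi|}\|g\|_{\supp\chi_i})$. The other part is $O(e^{R|\xi|}\sup\delta'^{\,l}|g|)$, by \eqref{E:Bell} and \eqref{E:dist}. Thus (c) holds.

Fix $R_1<R_2<R_3<R_4<R_0$. Let $U_0$ and $\beta$ be given by Proposition \ref{P:Main}, let $U'\ssubset U_0$ be a ball about $q$, and set $\mu=\beta(R_3-R_2)$. We claim that there are $c,\alpha>0$ with the following property: if $z\in V\cap\Omega$ and $\varepsilon=\delta'(F(z))$ is small, then
\begin{align}\label{E:step}
\dist\bigl(z,F^{-1}(y)\bigr)\lesssim\varepsilon^\alpha\qquad\text{for }|y-F(z)|\leq c\varepsilon.
\end{align}

By \eqref{E:dist}, $\delta(z)\geq\varepsilon^\kappa$. So $|\nabla F|\lesssim\varepsilon^{-\kappa}$ and $|\nabla^2F|\lesssim\varepsilon^{-2\kappa}$ on $B(z,\varepsilon^\kappa/2)$. By \eqref{E:Jlow}, there is a point $z_1$ with $|z_1-z|<\varepsilon^{\kappa+2}$ and $|J(z_1)|>\varepsilon^{\kappa(\kappa+2)}$. We may assume that $\zeta=F(z_1)$ is a regular value. Note that $|\zeta-F(z)|\lesssim\varepsilon^2$ and $|z_1|>R_3$. The bounds on $J(z_1)$, $\nabla F$ and $\nabla^2F$ show that $F$ is injective on a ball about $z_1$ whose radius is a fixed power of $\varepsilon$. Consequently,
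\begin{align}\label{E:sep}
|J(z_1)|^{-1}\prod_{x\in F^{-1}(\zeta),\,x\neq z_1}|z_1-x|\geq\varepsilon^{A}
\end{align}
for some $A$ depending only on $\kappa$, $m$ and $n$. Fix an integer $k\geq2(A+2n)/\mu$.

For almost every $\omega\in\C^n$ with $|\omega|=\varepsilon/2k$, the points $\zeta+l\omega$, $0\leq l\leq k$, are regular values. For each preimage $x\neq z_1$ of one of these points, take the complex affine function with gradient of length one which vanishes at $x$ and equals $|z_1-x|$ at $z_1$. Let $Q$ be the product of these functions. Its degree and coefficients are bounded. The function
\[
f=F_*(Qe^{\xi\cdot z})=Q(\partial_\xi)h_\xi
\]
vanishes at $\zeta+\omega,\dots,\zeta+k\omega$, and $f(\zeta)=Q(z_1)e^{\xi\cdot z_1}/J(z_1)$. Up to sign, $f(\zeta)$ is thus the $k$-th difference of $f$ with step $\omega$. Take $\xi=\beta k\log(1/\varepsilon)\,\ov{z_1}/|z_1|$. Then \eqref{E:Main} and Cauchy's estimates in $\xi$ give $|f(\zeta)|\lesssim\varepsilon^{-2n}e^{R_2|\xi|}$, so that
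\[
|Q(z_1)/J(z_1)|\lesssim\varepsilon^{\mu k-2n}.
\]

The function $v=\sum_i\log|z_1-G_i|$ is plurisubharmonic on $\Omega'$ and bounded above, independently of $z_1$. By \eqref{E:sep} and the choice of $k$, the last inequality implies
\[
\sum_{l=1}^kv(\zeta+l\omega)\leq\frac{\mu k}2\log\varepsilon+C.
\]
Average over $\omega$. Spherical means of $v$ increase with the radius, so the mean over the sphere of radius $\varepsilon/2k$ about $\zeta$ is at most $\frac\mu2\log\varepsilon+C$. The Poisson inequality then gives $v\leq c_n\mu\log\varepsilon+C$ on $B(\zeta,\varepsilon/4k)$, with $c_n>0$. As $\dist(z_1,F^{-1}(y))^m\leq e^{v(y)}$, this proves \eqref{E:step} with $c=1/8k$.

Now let $p_1\in V\cap b\Omega$ and $q_1=F(p_1)$. For small $s$, let $q(s)$ be the point at distance $s$ from $q_1$ on the inner normal. Choose $z\in\Omega$ with $|z-p_1|<s$ and $|F(z)-q_1|<s$. Moving first inward and then parallel to $b\Omega'$, we can join $F(z)$ to $q(s)$ by a finite sequence of points $\zeta_i\in\Omega'$ such that
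\[
|\zeta_{i+1}-\zeta_i|\leq c\,\delta'(\zeta_i),\qquad|\zeta_i-q_1|\lesssim s,\qquad\sum_i\delta'(\zeta_i)^\alpha\lesssim s^\alpha.
\]
Apply \eqref{E:step} along this sequence; for small $s$ the successive preimages stay in $V$. We find that $\dist(p_1,F^{-1}(q(s)))\to0$ as $s\to0$. Since $F^{-1}(q(s))$ has at most $m$ points, at most $m$ points of $V$ lie over $q_1$.
\end{proof}

\medskip
\noindent{\bf IV. Conclusion.}
\medskip

\begin{proof}[Proof of Theorem \ref{T:Main}]
Suppose the compact set $S$ is not empty. Choose a closed ball which contains $S$ and has a point $p\in S$ on its boundary. Take as origin the center of a larger ball which contains the first and is tangent to it at $p$. Then $|z|<|p|$ on $S\setminus\{p\}$. Lemma \ref{L:Fin}, with $q=F(p)$ and $R_0=|p|$, shows that $F$ has finite fibers on a neighborhood of $p$ in $\ov\Omega$. But $|z|^2$ has a maximum on $S$ at $p$, which contradicts Theorem \ref{T:Local}. Hence $F$ is smooth on $\ov\Omega$.

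Now place the origin outside $\ov\Omega$. Since $S$ is empty, Lemma \ref{L:Fin} applies to every $q\in b\Omega'$ with $R_0=\min_{\ov\Omega}|z|$. So every fiber has at most $m$ points.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:CR}]
In (i) we may assume that the map $F$ itself is uniformly continuous. By Theorem \ref{T:Main}, its extension is smooth and injective, hence a homeomorphism of the closures. The theorem then applies to $F^{-1}$ as well.

In (ii), let $\Omega$ and $\Omega'$ be the domains bounded by the two hypersurfaces. By the Hartogs--Bochner theorem, the map extends to a continuous map $F:\ov\Omega\to\C^n$ which is holomorphic on $\Omega$. Its Brouwer degree is $\pm1$ over $\Omega'$ and $0$ outside $\ov{\Omega'}$. Holomorphic maps preserve orientation, so a regular value has exactly one preimage in the first case and none in the second. It follows that $J\not\equiv0$ and $F(\Omega)\subset\ov{\Omega'}$.

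Suppose that $F(z)\in b\Omega'$ for some $z\in\Omega$. The fiber through $z$ clusters at no more than one point of $b\Omega$, so it is discrete by the maximum principle. Then $F$ is open at $z$, which is impossible. Hence $F:\Omega\to\Omega'$ is proper of degree one, and (i) applies.
\end{proof}

\end{document}
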